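# Characteristic polynomials of Wigner matrices: universality, Fisher–Hartwig asymptotics and multiplicative chaos

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the bulk correlation functions of characteristic polynomials of a real symmetric or complex Hermitian Wigner matrix agree with the Gaussian ones, up to an explicit factor. The result covers ratios, negative and fractional powers, and jump singularities, uniformly in the distances between the points. The entries need only have finite moments. We obtain closed Fisher–Hartwig asymptotics, and convergence to Gaussian multiplicative chaos for all nonnegative subcritical powers. Both are new even for the GOE. The main tool is a comparison theorem that needs only two matching moments and does not use Dyson Brownian motion.

## 1. Introduction

### 1.1 Previous results

Strahov and Fyodorov [SF] found the bulk asymptotics of products and ratios of characteristic polynomials for unitary invariant ensembles. They called universality for matrices with independent entries "the most challenging problem". Borodin and Strahov [BS] treated the GOE and GSE. To my knowledge, the best results since then are the following.

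- **Wigner matrices.** Asymptotics are known for products of two determinants [GK, Ko]. For Hermitian matrices with symmetric entry law, they are known for any even number of determinants [Sh]. These proofs need an observable that is polynomial in the entries. Universality of local statistics [TV, BEYY, BH] and the central limit theorem for the log-determinant [BM] do not control the moments, which come from rare events.
- **Fisher–Hartwig asymptotics.** These are known for the GUE [Kr, Ch] and the circular β-ensemble [CMNN]. Formulas of this type for general β were conjectured in [FF].
- **Multiplicative chaos.** Convergence is known for the GUE [BWW, CFLW], the circular β-ensemble [LN], and non-Hermitian i.i.d. matrices [CL]. For the GOE it is known for small powers [Ki], and [CL] records the full subcritical range as open.
- **The maximum.** The leading order is known for Wigner matrices, and universality up to tightness for Gaussian-divisible ones [BLZ]. The second order is known for the Gaussian ensembles [AZ], where an extension by higher moment matching is suggested.

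### 1.2 Setting

Let $\beta\in\{1,2\}$ and $\tau=2/\beta$. A *Wigner matrix* $H$ is an $N\times N$ real symmetric ($\beta=1$) or Hermitian ($\beta=2$) matrix with independent centered entries $h_{ab}$, $a\le b$. The variables $\sqrt N h_{ab}$ have one fixed law above the diagonal and another on it, both with all moments finite. We assume $\mathbb E|h_{12}|^2=1/N$, and $\mathbb Eh_{12}^2=0$ if $\beta=2$. Put
$$\kappa=N^2\mathbb E|h_{12}|^4-1-\tau,\qquad \sigma=N\mathbb Eh_{11}^2-\tau .$$
Let $G$ be the GOE or GUE matrix, for which $\kappa=\sigma=0$.

Let $\lambda_i$ be the eigenvalues and $\rho(x)=\sqrt{(4-x^2)_+}/2\pi$. For $\operatorname{Im}z>0$ put
$$\ell(z)=\sum_i\log(z-\lambda_i),\quad X(z)=\ell(z)-N\!\int\!\log(z-x)\rho(x)dx,\quad w(z)=\int\frac{\rho(x)dx}{z-x}.$$
Then $w+1/w=z$. These functions are extended to $\mathbb R$ by vertical limits, and to the lower half-plane by conjugation. We study
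$$F(H)=\prod_{j=1}^n|\det(z_j-H)|^{\gamma_j}\,e^{(\alpha_j+i\omega_j)\operatorname{Im}\ell(z_j)},\qquad \gamma_j,\alpha_j,\omega_j\in\mathbb R .$$
The choices $(\gamma,\alpha,\omega)=(1,0,\pm1)$ give $\det(z-H)$ and $\det(\bar z-H)$. For fixed $\delta\in(0,1)$, call $F$ *$\delta$-admissible* if:

- $n,|\gamma_j|,|\alpha_j|,|\omega_j|\le1/\delta$, $\ |\operatorname{Re}z_j|\le2-\delta$, and $0\le\operatorname{Im}z_j\le1/\delta$;
- $\operatorname{Im}z_j\ge\delta/N$ whenever $\gamma_j<0$;
- $\operatorname{Im}z_j\le1/(\delta N)$ whenever $\omega_j\ne0$.

### 1.3 Results

Define
$$a_k=\sum_j\big(\gamma_j\operatorname{Re}w(z_j)^k+\alpha_j\operatorname{Im}w(z_j)^k\big),\qquad \Xi=\frac\sigma2(a_1^2-a_2)+\frac\kappa4(a_2^2-a_4).$$

**Theorem 1 (universality).** Uniformly over $\delta$-admissible $F$,
$$\mathbb EF(H)=e^{\Xi}\,\mathbb EF(G)+o\big(\mathbb E|F(G)|\big).$$

The functions of [SF] have $K$ determinants in the numerator and $L$ in the denominator, with $K+L$ even, at points within $O(1/N)$ of $E=2\cos\vartheta$. For them $a_k\to(K-L)\cos k\vartheta$. By Theorem 2(i) below,
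$$\mathbb E|F(G)|\asymp N^{(K-L)^2/2\beta}e^{N(K-L)(E^2-2)/4},$$
which is the scale of the Gaussian formulas. So those formulas hold for every Wigner matrix after multiplication by $e^\Xi$. For ratios ($K=L$) this factor tends to $1$.

Next, with independent standard real Gaussians $\xi_k$, define
$$\mathcal X(z)=\frac{\tau-1}2\log(1-w^2)-\frac\sigma2w^2-\frac\kappa4w^4-\sum_{k\ge1}\sqrt{v_k}\,\xi_kw^k,$$
where $w=w(z)$, $v_1=\tau+\sigma$, $v_2=(\tau+\kappa)/2$, and $v_k=\tau/k$ for $k\ge3$. For admissible $W$ with all $\omega_j=0$, put
$$\widetilde W=e^{\sum_j(\gamma_j\operatorname{Re}X(z_j)+\alpha_j\operatorname{Im}X(z_j))},\qquad \Gamma(W)=\mathbb E\,e^{\sum_j(\gamma_j\operatorname{Re}\mathcal X(z_j)+\alpha_j\operatorname{Im}\mathcal X(z_j))}.$$
Let $W^\sharp$ be $W$ with each $z_j$ raised, if necessary, to height $1/(4\pi N\rho(\operatorname{Re}z_j))$.

**Theorem 2 (Fisher–Hartwig asymptotics).**

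(i) Uniformly over $\delta$-admissible $W$, we have $\mathbb E\widetilde W(H)\asymp\Gamma(W^\sharp)$.

(ii) There are universal constants $C_\beta(\gamma,\alpha)>0$ such that, for fixed exponents and fixed distinct points,
$$\mathbb E\widetilde W(H)\sim\Gamma(W^\sharp)\prod_{j:\,z_j\in\mathbb R}C_\beta(\gamma_j,\alpha_j).$$

(iii) For distinct $E_j\in(-2,2)$, $\gamma_j\ge0$ and $r_j=\sqrt{4-E_j^2}$,
$$\mathbb E\prod_j|\det(E_j-H)|^{\gamma_j}\sim e^\Xi\prod_jC_\beta(\gamma_j,0)\,e^{N\gamma_j(E_j^2-2)/4}(Nr_j)^{\frac{\gamma_j^2}{2\beta}}r_j^{\gamma_j(\frac1\beta-\frac12)}\prod_{i<j}|E_i-E_j|^{-\frac{\gamma_i\gamma_j}\beta}.$$
In terms of Euler's $\Gamma$ and Barnes' $\mathsf G$,
$$C_2(\gamma,0)=\frac{\mathsf G(1+\frac\gamma2)^2}{\mathsf G(1+\gamma)},\qquad C_1(\gamma,0)=2^{-\gamma^2}(2\pi)^{\gamma/2}\,\frac{\Gamma(\frac{\gamma+1}2)\,\mathsf G(\frac12)}{\mathsf G(\gamma+\frac32)}.$$

For example, a uniformly random symmetric $\pm1$ matrix $A$ satisfies, for every $\gamma\ge0$,
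$$\mathbb E|\det A|^\gamma\sim2^{\gamma/2}C_1(\gamma,0)\,(2N/e)^{\gamma^2/2}(N/e)^{\gamma N/2}.$$

**Theorem 3 (chaos).** Let $\gamma\ge0$ and $\gamma^2+\alpha^2<2\beta$, and put $Z=\gamma\operatorname{Re}X+\alpha\operatorname{Im}X$. Then $e^{Z(x)}dx/\mathbb Ee^{Z(x)}$ converges in law, in the vague topology on $(-2,2)$, to the Gaussian multiplicative chaos of $\mathcal Z=\gamma\operatorname{Re}\mathcal X+\alpha\operatorname{Im}\mathcal X$.

The comparison method applies to general observables. Let $F$ be smooth and invariant under orthogonal or unitary conjugation. For diagonal $\Lambda$, let $\|D^kF(\Lambda)\|$ be the supremum of $|D^kF(\Lambda)[A_1,\dots,A_k]|$ over $A_l$ with all entries at most $1/N$ in modulus. Call $\Lambda$ *$\varepsilon$-tame* if $\|\Lambda\|\le N^\varepsilon$ and every interval of length $1/N$ contains at most $N^\varepsilon$ eigenvalues.

For $M\ge1$ and a positive invariant function $W$, call $F$ *$(M,W)$-regular* if there are fixed $\varepsilon_0,C_0>0$ such that, for $0\le k\le9$,
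$$\|D^kF(\Lambda)\|\le\begin{cases}M\,W(\Lambda)&\text{for $\varepsilon_0$-tame }\Lambda,\\ (N+\|\Lambda\|)^{C_0}W(\Lambda)&\text{for all }\Lambda.\end{cases}$$
With standard Gaussians $\xi_1,\xi_2$ independent of each other and of the matrices, put
$$\varphi_t(x)=x+\frac1N\Big(\sqrt{\sigma_+-t\sigma}\,\xi_1+\sqrt{\tfrac{\kappa_+-t\kappa}2}\,\xi_2x+(1-t)\big(\tfrac\sigma2x+\tfrac\kappa4(x^3-2x)\big)\Big).$$

**Theorem 4 (two moment theorem).** If $F$ is $(M,1)$-regular, then for every $\varepsilon>0$,
$$\mathbb EF(\varphi_1(H))-\mathbb EF(\varphi_0(G))=O(MN^{-1/2+\varepsilon}).$$

The deterministic part of $\varphi_0$ agrees with the mean eigenvalue shift found in [LS].

**Corollary 5 (maximum).** Let $m_I=\max_{E\in I}\operatorname{Re}X(E)$. Let $I,I'\subset(-2,2)$ be compact with $I\subset\operatorname{int}I'$, and let $\varepsilon>0$. There is $K$ such that, for large $N$ and all $b\ge0$,
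$$\mathbb P(m_I(H)>b+K)\le\mathbb P(m_{I'}(G)>b)+\varepsilon .$$
The same holds with $H$ and $G$ exchanged. Consequently, for $I=\{\delta\le|E|\le2-\delta\}$,
$$m_I(H)=\sqrt{2/\beta}\,\big(\log N-(\tfrac34+o_{\mathbb P}(1))\log\log N\big).$$

We do not treat spectral edges or sparse matrices. The proofs have three main steps. Tilting by $|F|$ changes the conditional law of one row only polynomially, so the local law survives (§2). Making four rows Gaussian turns the fourth-order Lindeberg term into a deformation of the spectrum (§3). A convexity argument shows that this deformation acts as a scalar (§5).

## 2. The local law under the tilted measure

A *weight* is an admissible $W$ with all $\omega_j=0$ and all $\operatorname{Im}z_j\ge\delta/N$. The constant $1$ is a weight. We write $\mathbb P_W$, $\langle\cdot\rangle_W$ and $\|\cdot\|_p$ for probability, expectation and $L^p$ norm under $W\,d\mathbb P/\mathbb EW$. An event is *overwhelming* if its complement has $\mathbb P_W$-probability $O(N^{-D})$ for every $D$. We write $A\prec B$ if $\{|A|\le N^\varepsilon B\}$ is overwhelming for every $\varepsilon>0$.

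As in [KY], let $H_t$ be the Wigner matrix whose entry laws are mixtures, with mass $t$ on those of $H$ and mass $1-t$ on those of $G$. A *hybrid* is a self-adjoint matrix with independent entries $h_{ab}$, $a\le b$, such that:

- each moment of $\sqrt Nh_{ab}$ is uniformly bounded;
- its law agrees with that of $H_t$ outside $O(1)$ rows and columns;
- all but $O(1)$ off-diagonal entries match those of $G$ to second order.

**Lemma 6.** Let $W$ be a weight. Every hybrid $H$, with unit eigenvectors $u_i$, satisfies the following.

(a) $h_{ab}\prec N^{-1/2}$, $\ N^{-1}\operatorname{Tr}H^2-1\prec N^{-1/2}$, and $\langle\|H\|^p\rangle\le N^{C_p}$.

(b) $|u_i(a)|^2\prec1/N$, and for each $\varepsilon>0$ the spectrum is $\varepsilon$-tame with overwhelming probability.

(c) $\mathbb EW(H)=N^{o(1)}\mathbb EW(H_t)$.

*Proof.* Let $R=(z-H)^{-1}$ and $g=N^{-1}\operatorname{Tr}R$. A superscript $(a)$ refers to the minor without row and column $a$. We have $e^{\ell-\ell^{(a)}}=1/R_{aa}$, and interlacing gives $|\operatorname{Im}(\ell-\ell^{(a)})|\le\pi$. Hence
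$$W(H)/W(H^{(a)})\asymp\prod_j|R_{aa}(z_j)|^{-\gamma_j}.\tag{2.1}$$
Let $h_a$ be column $a$ and $\eta=\operatorname{Im}z$. Schur's formula
$$1/R_{aa}=z-h_{aa}-\sum_{b,c\ne a}h_{ab}R^{(a)}_{bc}h_{ca}$$
gives $\eta\le|1/R_{aa}|\le|z|+|h_a|+|h_a|^2/\eta$. So the ratio (2.1) and its inverse are at most $(N+|h_a|)^C$. Conditioning on the minor and using Cauchy–Schwarz, we get for any random variable $Y$
$$\langle|Y|\rangle\le N^C\operatorname{ess\,sup}\ \mathbb E\big[|Y|^2\,\big|\,H^{(a)}\big]^{1/2}.\tag{2.2}$$
Thus large deviation estimates for a single row remain valid under $\mathbb P_W$. This proves (a).

The standard one-row estimate [BK, Lemma 3.6] says that the quadratic form in Schur's formula differs from $N^{-1}\operatorname{Tr}R^{(a)}$ by $\prec N^{-1}\|R^{(a)}\|_{\rm HS}$. The $O(1)$ exceptional entries obey the same bound. Also $\|R^{(a)}\|_{\rm HS}^2=|\operatorname{Im}\operatorname{Tr}R^{(a)}|/\eta$ and $|\operatorname{Tr}R-\operatorname{Tr}R^{(a)}|\le\pi/\eta$.

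Fix a small $\varepsilon$ and put $\theta=N^{-\varepsilon/3}$. By a union bound over a net, with overwhelming probability
$$|1/R_{aa}-(z-g)|\le\theta(1+|g|)^{1/2}\tag{2.3}$$
for all $a$, all $|\operatorname{Re}z|\le N$ and all $N^{-1+\varepsilon}\le\eta\le N$.

While $|g-w|\le1/4$ we have $|z-g|\ge3/4$, and (2.3) gives $(g-w)(g-1/w)=O(\theta)$. Start at $\eta=N$ and decrease $\eta$. The gap $|w-1/w|=|z^2-4|^{1/2}$ decreases. Continuity keeps $g$ within $O(\sqrt\theta)$ of $w$ while the gap exceeds $C\sqrt\theta$. After that, both roots are within $O(\sqrt\theta)$ of $w$. Therefore, on the whole region,
$$1/R_{aa}=1/w+o(1).\tag{2.4}$$
At $z=\lambda_i+iN^{-1+\varepsilon}$ this gives $|u_i(a)|^2\le CN^{-1+\varepsilon}/(1+|\lambda_i|)$. Summing over $a$ bounds $|\lambda_i|$, and $|g|\le C$ bounds the local eigenvalue counts. This proves (b).

For (c), let the hybrid $H'$ share the minor $H^{(a)}$ and have an independent row $a$. By (2.2), the estimates (2.3) and (2.4) hold for $R'_{aa}$ as well, under the measure tilted by $W(H)$. Since $|\partial_\eta\log R_{aa}|\le1/\eta$, both $|R_{aa}(z_j)|$ and $|R'_{aa}(z_j)|$ lie in $[N^{-2\varepsilon},N^{2\varepsilon}]$. By (2.1), $W(H)\le N^{C\varepsilon}W(H')$ with $\mathbb P_W$-probability at least $1/2$. Hence $\mathbb EW(H)\le2N^{C\varepsilon}\mathbb EW(H')$. Exchange the two matrices and repeat for $O(1)$ rows. ∎

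## 3. The effect of the entry distribution

Define $L_pF=N^{-1}DF(H)[p(H)]=N^{-1}\sum_ip(\lambda_i)\partial_{\lambda_i}F$. Let $p_1=1$, $p_2=x$, $p_4=x^3-2x$, and $\mathcal L_k=L_{p_k}$. In this section $A\approx B$ means that $A-B=O(MN^{-1/2+\varepsilon}\,\mathbb EW(H_t))$ for every $\varepsilon>0$.

**Proposition 7.** If $W$ is a weight and $F$ is $(M,W)$-regular, then uniformly in $t\in[0,1]$,
$$\frac d{dt}\mathbb EF(H_t)\approx\mathbb E\,\mathcal GF(H_t),\qquad \mathcal G=\frac\sigma2(\mathcal L_1^2+\mathcal L_2)+\frac\kappa4(\mathcal L_2^2+\mathcal L_4).$$

*Proof.* Extend $DF[A]$ to all matrices $A$, by complex linearity if $\beta=2$ and by symmetrizing $A$ if $\beta=1$. With matrix units $e_{ab}$, put $\nabla_{ab}F=(\nabla F)_{ab}=DF[e_{ba}]$. Then $\nabla_{ab}h_{ba}=1/\tau$ for $a\ne b$.

*Step 0: basic bounds.* Let $\Phi=D^kF(H)[A_1,\dots,A_k]$, where each $A_l$ is a product of copies of $H$ and at least one matrix unit. An example is $(H^m\nabla F)_{ab}$. Entrywise derivatives of $\Phi$ are sums of such expressions.

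By Lemma 6(b), each $A_l$ has entries $\prec1/N$ in the eigenbasis. So for every hybrid and $k\le9$,
$$\mathbb E|\Phi|=O(MN^\varepsilon\,\mathbb EW(H_t)).$$
Here we used Lemma 6(c). The exceptional event is handled by the crude regularity bound and Lemma 6(a).

By (2.2), the bound persists after multiplication by a power of $\sqrt N|h_{ab}|$, also when $\Phi$ is evaluated with that entry scaled by a factor in $[0,1]$. This controls Taylor remainders, and gives two facts for $k\le6$.

- **(L)** $\mathbb E\Phi$ changes by $\approx0$ if we change the laws of $O(N)$ off-diagonal entries keeping two moments, and of $O(1)$ further entries arbitrarily, within the class of hybrids.
- **(I)** For $H_t$ and $a\ne b$, $\ \mathbb E[h_{ab}\Phi]=\frac\tau N\mathbb E\nabla_{ab}\Phi+O(MN^{-3/2+\varepsilon}\mathbb EW)$.

*Step 1: expansion.* By exchangeability,
$$\frac d{dt}\mathbb EF(H_t)=\binom N2B_{12}+NB_{11}.$$
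Here $B_{ab}$ is the change in $\mathbb EF$ when the law of entry $(a,b)$ passes from that of $G$ to that of $H$. Expand around $h_{ab}=0$. In $B_{11}$, orders zero and one cancel, and the third-order remainder contributes $\approx0$ to the total. In $B_{12}$, orders up to two cancel, and the fifth-order remainder contributes $\approx0$.

*Step 2: the third order is negligible.* Let $\Phi$ be a third derivative of $F$ in the entry $(1,2)$, evaluated at $h_{12}=0$. It is odd under a change of sign of row and column 1. So $2\mathbb E\Phi$ is the difference caused by reflecting the laws of $h_{1c}$, $c\ge3$.

Reflect these laws one at a time and expand to third order. Step $c$ contributes $O(MN^{-2+\varepsilon}\mathbb EW)$, plus $N^{-3/2}$ times a bounded combination of terms $\mathbb E\Phi_c$. Here $\Phi_c$ is a third derivative of $\Phi$ in the entry $(1,c)$, evaluated at a hybrid. It is odd under a change of sign of row and column 2, so $\mathbb E\Phi_c\approx0$ by (L).

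Therefore $\mathbb E\Phi=O(MN^{-1+\varepsilon}\mathbb EW)$. The third order contributes $O(N^{1/2})\,\mathbb E\Phi\approx0$.

*Step 3: four Gaussian rows.* Let $T_k$ be the form $\mathbb ED^kF(H_t)$ restricted to the upper left $4\times4$ block, for $k=2,4$. By (L), it changes by $\approx0$ if one entry is set to zero, or if the first four rows and columns are replaced by those of $G$.

After the latter replacement the form is invariant under $O(4)$ or $U(4)$. It is therefore a polynomial in traces of powers:
$$T_2[A,A]\approx d_1\operatorname{Tr}A^2+d_2(\operatorname{Tr}A)^2,$$
$$T_4[A,A,A,A]\approx d_3\operatorname{Tr}A^4+d_4(\operatorname{Tr}A^2)^2\quad\text{if }\operatorname{Tr}A=0 .$$
For $A=xe_{12}+\bar xe_{21}$, the last expression is $|x|^4(2d_3+4d_4)$. Thus
$$\frac d{dt}\mathbb EF(H_t)\approx\frac\sigma2(d_1+d_2)+\frac\kappa{48}(2d_3+4d_4).\tag{3.1}$$
Polarization identifies the coefficients:
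$$d_1\approx\tau\,\mathbb E\nabla_{12}\nabla_{21}F,\qquad d_3\approx6\tau^3\,\mathbb E\nabla_{12}\nabla_{23}\nabla_{34}\nabla_{41}F,$$
$$d_2\approx\mathbb E\nabla_{11}\nabla_{22}F,\qquad d_4\approx3\tau^2\,\mathbb E\nabla_{12}\nabla_{21}\nabla_{34}\nabla_{43}F .$$

*Step 4: contracting cycles.* Let $\mathsf D$ be a product of derivatives with indices in a bounded set $S$. Let $a,c\in S$ and $b\notin S$. Average over $b\notin S$ by exchangeability, and apply (I). This gives
$$\tau\,\mathbb E\,\mathsf D\nabla_{ab}(H^m\nabla F)_{bc}\approx\mathbb E\,\mathsf D\Big[(H^{m+1}\nabla F)_{ac}-\sum_{b'\in S}h_{ab'}(H^m\nabla F)_{b'c}\Big].\tag{3.2}$$
A term of the last sum is $\approx0$ unless a derivative falls on $h_{ab'}$.

Put $c_{n,m}=\mathbb E\nabla_{12}\cdots\nabla_{n-1,n}(H^m\nabla F)_{n1}$, so that $c_{1,m}=\mathbb EL_{x^m}F$. Then (3.2) yields
$$\tau c_{2,m}\approx c_{1,m+1},\qquad\tau c_{3,1}\approx c_{2,2}-c_{1,1}/\tau,\qquad\tau c_{4,0}\approx c_{3,1}-c_{2,0}/\tau .$$
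Hence $d_1\approx\mathbb E\mathcal L_2F$ and $d_3\approx6(c_{1,3}-2c_{1,1})=6\,\mathbb E\mathcal L_4F$. Averaging over both indices gives $d_2\approx\mathbb E\mathcal L_1^2F$.

Finally, use (3.2), average over the index 1, and use (3.2) for $\mathcal L_2F=N^{-1}\sum_a(H\nabla F)_{aa}$:
$$d_4\approx3\tau\,\mathbb E\nabla_{34}\nabla_{43}(H\nabla F)_{11}\approx3\tau\,\mathbb E\nabla_{34}\nabla_{43}\mathcal L_2F\approx3\,\mathbb E\mathcal L_2^2F .$$
Substituting in (3.1) finishes the proof. ∎

We record one bound for later use. The derivative $D^k\ell(z)[A_1,\dots,A_k]$ is a sum of traces of the form $-\operatorname{Tr}(RA_1\cdots RA_k)$. So for $\varepsilon$-tame $\Lambda$, $k\ge1$ and $|\operatorname{Im}z|\ge\delta/N$,
$$\|D^k\ell(z)\|\le C\Big(N^{-1}\sum_i|z-\lambda_i|^{-1}\Big)^k\le C(N^\varepsilon\log N)^k.\tag{3.3}$$

## 4. Proofs of Theorem 4 and Corollary 5

*Proof of Theorem 4.* Let $F_t=\mathbb E_\xi\,F\circ\varphi_t$. Suppose that $\Lambda$ is $\varepsilon$-tame and $|\xi_i|\le N^\varepsilon$. Larger $\xi_i$ contribute negligibly.

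The map $\varphi_t$ moves eigenvalues by $O(N^{-1+3\varepsilon})$, so $\varphi_t(\Lambda)$ is $\varepsilon_0$-tame when $\varepsilon$ is small. Products of matrices with entries $O(1/N)$ again have entries $O(1/N)$. The chain rule therefore shows that $F_t$ is $(MN^{C\varepsilon},1)$-regular.

Gaussian integration by parts in $\xi$, together with $\varphi_t'-1,\ \varphi_t''=O(N^{-1+C\varepsilon})$, gives
$$\partial_tF_t=-\mathcal GF_t+O(MN^{-1+C\varepsilon})$$
on tame spectra. By Proposition 7, $\frac d{dt}\mathbb EF_t(H_t)=O(MN^{-1/2+C\varepsilon})$. Integrate over $t$. ∎

*Proof of Corollary 5.* Outside an event of small probability, $\|H\|,\|G\|\le3$ and the $\xi_i$ are bounded. Put $m_I^*=\max_{E\in I}\operatorname{Re}X(E+i/N)$. Then
$$m_I-C\le m_I^*\le(m_{I'})_++C .$$
The first inequality is monotonicity of $|\det|$ in the height. For the second, write $\operatorname{Re}X(E+i/N)$ as a Poisson integral. The complement of $I'$ has mass $O(1/N)$, and $\operatorname{Re}X\le CN$ on $\mathbb R$.

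Next, $|\varphi_t(E)+i/N-\varphi_t(\lambda)|=(1+O(1/N))\,|E+i/N-\lambda|$. So applying $\varphi_t$ changes $m^*$ by $O(1)$, after moving the set by $O(1/N)$.

Finally, for an intermediate set $J$, the maximum $m_J^*$ is within $O(1)$ of
$$S=(\log N)^{-1}\log\sum_EN^{\operatorname{Re}X(E+i/N)},$$
where $E$ runs over an $N^{-2}$-net of $J$. By (3.3), a smooth step function of $S-b$ is $(N^{1/4},1)$-regular. Theorem 4 now gives the comparison. The displayed expansion holds for $G$ and every $\delta$ by [AZ, Corollary 1.3], and hence for $H$. ∎

## 5. Proof of Theorem 1

The matrix in this section is $H_t$, with $t$ arbitrary. Let
$$\mathcal D=\{z:\ |\operatorname{Re}z|\le2-\delta,\ \delta/N\le\operatorname{Im}z\le1/\delta\},$$
where we decrease $\delta$ when necessary. Put $\Delta=g-w=X'/N$ and $\ell_m=N^{-m}\ell^{(m)}$. Then $\ell_1=g$ and $|\ell_{m+1}(z)|\le m!\,|g(z)|/(N\eta)^m$.

Until §5.4, all points lie in $\mathcal D$. We write $F=\exp\sum_jc_j\ell(\zeta_j)$, where the $\zeta_j$ run through the $z_j$ and their conjugates. The two coefficients belonging to $z_j$ add up to $\gamma_j$. Let $W=|F|$.

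An *observable* is a product $\Psi=F\Phi$, where $\Phi$ is a polynomial of bounded degree and coefficients in finitely many $\ell_m(\zeta_j)$, $m\ge1$. Points with zero exponents are allowed. By (3.3) and Cauchy's estimate, $\Psi$ is $(N^\varepsilon,W)$-regular for every $\varepsilon>0$.

### 5.1 Loop equations

Let $P=g^2-zg+1$, $\ Q=P-(\tau-1)\ell_2$, and $V_z=N^{-2}\sum_i(z-\lambda_i)^{-1}\partial_{\lambda_i}$. Then
$$V_z\ell(\zeta)=\frac{g(z)-g(\zeta)}{N(z-\zeta)}.\tag{5.1}$$
We have $zg-1=N^{-1}\sum h_{ab}R_{ba}$ and $\tau\sum\nabla_{ab}R_{ba}=(\operatorname{Tr}R)^2+(\tau-1)\operatorname{Tr}R^2$. The entries of $R$ are $\prec1$, so (I) applies to $R_{ba}\Psi$. The terms with $a=b$ are negligible. Hence, for $z$ or $\bar z$ in $\mathcal D$,
$$\mathbb E[Q(z)\Psi+\tau V_z\Psi]=O(N^{-1/3})\,\mathbb EW.\tag{5.2}$$
For $t=0$ the right side is exactly zero. Untilted versions of (5.2) are used in [BH]. The next proof adapts the moment method of [BMP].

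**Lemma 8.** Let $W$ be a weight and $z\in\mathcal D$.

(a) For every $p$, $\ \|P(z)\|_p+\|\Delta(z)\|_p\le C/(N\eta)+o(1)$. The term $o(1)$ is absent if $t=0$.

(b) Moving the points of $W$ along paths of length $O(1/N)$ in $\mathcal D$ changes $\log\mathbb E\widetilde W$ by at most $C\sum_j\int|dz_j|/\operatorname{Im}z_j+o(1)$.

(c) $\langle e^{K|g(z)|}\rangle\le C_K$ for every $K$.

*Proof.* Put $B=1+|g(z)|+\sum_j|g(z_j)|$ and $A=B/(N\eta)$. Then $|\ell_2(z)|\le A$ and $|V_zP|+|V_z\bar P|\le CA^2$.

Also $|V_z\log W|\le CA$. Indeed, when $|z-\zeta_j|\ge\eta/2$ we use (5.1), and otherwise we use $|\zeta_j-\lambda|\ge|z-\lambda|/2$.

Taking $\Psi=WP^{q-1}\bar P^q$ in (5.2) gives
$$\langle|P|^{2q}\rangle\le C\langle|P|^{2q-1}A+|P|^{2q-2}A^2\rangle+o(1).$$
Thus $\|P\|_{2q}\le C\|B\|_{2q}/(N\eta)+o(1)$. Since $g^2=P+zg-1$, the finite number $B_*=\sup_{\mathcal D}\|g\|_{2q}$ satisfies $B_*^2\le C(1+B_*)$. So $B_*\le C$. Finally, $P=\Delta\,(g-1/w)$, and $\operatorname{Im}(1/w-g)\ge c$ on $\mathcal D$. This proves (a).

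The gradient of $\log\mathbb E\widetilde W$ in $z_j$ is $O(N\|\Delta(z_j)\|_1)$, which gives (b).

By Cauchy's formula, $\Delta(z)$ is an average of bounded multiples of $X(z')-X(z)$ over the circle $|z'-z|=\delta/2N$. Exponential moments of these differences are bounded by (b), starting from two coincident points with opposite exponents. Jensen's inequality gives (c). ∎

### 5.2 Microscopic translation invariance

To prove uniform statements we argue along subsequences. So we may assume that all parameters converge, and that $N\operatorname{Im}z_j$ and $N\operatorname{Re}(z_i-z_j)$ converge in $[-\infty,\infty]$. The points with $N\operatorname{Im}z_j$ bounded then split into *clusters* of diameter $O(1/N)$, at mutual distances $\gg1/N$.

Fix a cluster $\mathcal C$, and let $E$ be the real part of one of its points. Let $\Psi_s$ be $\Psi$ with this cluster shifted by $s/N$, and let $\partial\Psi=\frac d{ds}\Psi_s|_{s=0}$. Put
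$$\gamma_{\mathcal C}=\sum_{\mathcal C}\gamma_j,\qquad b=\lim\sum_{\mathcal C}\big(\gamma_j\operatorname{Re}w(z_j)+\alpha_j\operatorname{Im}w(z_j)\big).$$

**Lemma 9.** Every observable satisfies $\mathbb E\,\partial\Psi=b\,\mathbb E\Psi+o(\mathbb EW)$.

*Proof.* Fix a large $y$, and let $z=E+iy/N$ and $\mathcal V=\frac{iy}2(V_z-V_{\bar z})$. Suppose that $\zeta$ or $\bar\zeta$ lies in $\mathcal C$. Then (5.1), its $\zeta$-derivatives and Lemma 8 give, in every $L^p$,
$$\mathcal V\ell(\zeta)=\tfrac E2-\ell_1(\zeta)+O(1/y)+o(1),\qquad\mathcal V\ell_m(\zeta)=-\ell_{m+1}(\zeta)+O(1/y)+o(1).$$
For the other points, both left sides are $o(1)$. Define the real random variable
$$Y_y=\tau^{-1}\operatorname{Re}\big(iyQ(z)\big)+\gamma_{\mathcal C}E/2 .$$
Equation (5.2) at $z$ and $\bar z$ gives
$$\mathbb E[Y_y\Psi]=\mathbb E\,\partial\Psi+\big(O_\Psi(1/y)+o(1)\big)\mathbb EW.\tag{5.3}$$
By Lemma 8 and Cauchy's estimate, $\|Y_y\|_2\le C+o(1)$ and $\|\partial Y_y\|_2\le C/y+o(1)$, with $C$ independent of $y$.

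Let $u_N(s)=\mathbb EW_s/\mathbb EW$. By Lemma 8, each ratio $u_N^{(k)}/u_N$ is locally bounded, uniformly in $N$. So along a subsequence $u_N\to u>0$ in $C^2_{\rm loc}$.

Apply (5.3) to the observables $W$, $\partial W$ and $Y_yW$. This gives
$$\langle Y_y\rangle=u'(0)+O(1/y)+o(1),\qquad\langle Y_yY_{y'}\rangle=u''(0)+O(1/y)+O_y(1/y')+o(1).$$
Choose $y_1\ll\dots\ll y_k$ so that these errors, and the errors in (5.3) for the given $\Psi$, are at most $1/k$. Let $\bar Y$ be the average of the $Y_{y_i}$. For large $N$,
$$0\le\big\langle(\bar Y-u'(0))^2\big\rangle\le u''(0)-u'(0)^2+C/k.\tag{5.4}$$
Hence $(\log u)''(0)\ge0$. The same argument applies to every $W_s$, so $\log u$ is convex.

Now shift the cluster by raising it a distance $|s|/N$, moving it across, and lowering it again. Lemma 8(b) gives
$$|\log u(s)-bs|\le C\log(2+|s|).$$
A convex function of sublinear growth is constant, so $u(s)=e^{bs}$. Then (5.4) reads $\|\bar Y-b\|_2^2\le C/k$. By (5.3) and Cauchy–Schwarz,
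$$|\mathbb E\,\partial\Psi-b\,\mathbb E\Psi|\le Ck^{-1/2}\,\mathbb EW$$
for large $N$. Let $k\to\infty$. ∎

### 5.3 Theorem 1 for points in $\mathcal D$

For $k=1,2,4$ we have $\int p_k(x)\rho(x)(\zeta-x)^{-1}dx=w(\zeta)^k$. The polynomial $(p_k(\zeta)-p_k(x))/(\zeta-x)$ has degree at most two in $x$. So Lemmas 6(a) and 8 give, in every $L^p$,
$$\mathcal L_k\ell(\zeta)=-p_k(\zeta)\Delta(\zeta)-w(\zeta)^k+o(1),\qquad\mathcal L_k\ell_m(\zeta)=-p_k(\zeta)\ell_{m+1}(\zeta)+o(1).$$
At points with $N|\operatorname{Im}\zeta|\to\infty$, both $\Delta$ and $\ell_{m+1}$ are $o(1)$. At a cluster, $p_k(E)w(E)-w(E)^k$ is real, so its contribution does not depend on the $\omega_j$. Consequently
$$\mathcal L_k\Psi=-a_k\Psi-\sum_{\mathcal C}p_k(E_{\mathcal C})(\partial_{\mathcal C}-b_{\mathcal C})\Psi+o(1)\,W .$$
By Lemma 9, $\mathbb E\mathcal L_k\Psi=-a_k\mathbb E\Psi+o(\mathbb EW)$.

The functions $\mathcal L_1F$ and $\mathcal L_2F$ are again observables, so this identity can be iterated. Proposition 7 becomes
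$$\frac d{dt}\mathbb EF(H_t)=\Xi\,\mathbb EF(H_t)+o\big(\mathbb EW(H_t)\big),$$
uniformly in $t$. For $F=W$ this gives $\mathbb EW(H_t)=e^{t\Xi+o(1)}\mathbb EW(G)$. Integrating the equation for general $F$ then proves the theorem in this case.

### 5.4 Passing to the real axis

Let $F$ be $\delta$-admissible. Let $W$ be $|F|$ with every point raised to height at least $\delta/N$. For $r\le\delta$, let $F'$ be obtained from $F$ by moving points vertically within the strip $0\le\operatorname{Im}z<r/N$.

**Lemma 10.** Uniformly, $\mathbb E|F|\asymp\mathbb EW$ and $\lim_{r\to0}\limsup_N\mathbb E|F-F'|/\mathbb EW=0$.

*Proof.* Consider a point of $F$ below height $\delta/N$, with real part $E$. Put $\mathfrak g=|g(E+i/N)|$ and $d=N\min_i|E-\lambda_i|$. For $\eta\le1/N$, the resolvent identity gives $|g(E+i\eta)|\le(2+1/d)\mathfrak g$. So for $\eta,\eta'\le1/N$,
$$|\ell(E+i\eta)-\ell(E+i\eta')|\le N|\eta-\eta'|\,(2+1/d)\,\mathfrak g.\tag{5.5}$$
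The imaginary part of this difference is $O(\mathfrak g)$ regardless of $d$. Indeed, at most $2\mathfrak g$ eigenvalues lie within $1/N$ of $E$, each contributes at most $\pi$, and the others are handled as in (5.5) with $d=1$.

The modulus of the determinant increases with the height, and $\gamma_j\ge0$ at these points. Thus $|F|,|F'|\le We^{C\sum\mathfrak g}$. By Lemma 8(c), $F/W$ and $F'/W$ are bounded in $L^2(\mathbb P_W)$. In view of (5.5), both claims follow once we show
$$\limsup_N\mathbb P_W(d\le r)\le Cr .$$

Put
$$\Phi=-r\operatorname{Im}g(E+ir/N)=\sum_i\frac{r^2}{r^2+N^2(\lambda_i-E)^2}.$$
Then $\mathbf 1_{d\le r}\le2\Phi$ and $\int_0^1\Phi_s\,ds\le Cr\mathfrak g$. Integrating Lemma 9 gives
$$\langle\Phi\rangle=\int_0^1e^{-bs}\big\langle\Phi_sW_s/W\big\rangle ds+o(1)\le Cr\big\langle\mathfrak g\sup_{0\le s\le1}W_s/W\big\rangle+o(1).$$
The supremum is at most $\exp(C\sum_j\int_0^1|g(z_j+s/N)|ds)$, where the $z_j$ are the points of $W$. By Jensen's inequality and Lemma 8(c), the last expectation is bounded independently of $r$. ∎

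To finish the proof of Theorem 1, raise all points to height at least $r/2N$ and apply §5.3. Then let $r\to0$, using Lemma 10 for both $H$ and $G$. ∎

## 6. Proof of Theorem 2

The parameters $\kappa$ and $\sigma$ multiply $\Gamma(W)$ by exactly $e^\Xi$. By Theorem 1 we may therefore take $H=G$. We use two classical facts.

- **(F1)** For a fixed weight with non-real points, $\mathbb E\widetilde W(G)\to\Gamma(W)$ [Jo].
- **(F2)** If $E_N\to E\in(-2,2)$, the points $N\rho(E)(\lambda_i-E_N)$ converge in law to the process $\mathrm{Sine}_\beta$ [VV]. This process is stationary. For $\beta=1,2$ it is ergodic, because it is Pfaffian or determinantal with a kernel that vanishes at infinity [Me].

Put $\mathcal R(W)=\log\mathbb E\widetilde W-\log\Gamma(W)$.

### Step 1: the Gaussian approximation

Write $W=\exp\sum c_j\ell(\zeta_j)$ and $f[z,\zeta]=(f(z)-f(\zeta))/(z-\zeta)$. Let $\mu(z)$ be the mean of $\mathcal X'(z)$ under the corresponding tilt of $\mathcal X$. The covariance of $\mathcal X$ is $-\tau\log(1-w(z)w(\zeta))$, and direct computation gives
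$$(z-2w)\mu=-(\tau-1)w'+\tau\sum_jc_jw[z,\zeta_j].$$
Since $P=(2w-z)\Delta+\Delta^2$, the exact equation (5.2) for $W\Phi$ becomes
$$(z-2w)\big\langle(X'(z)-\mu(z))\Phi\big\rangle=\langle\mathcal E\Phi\rangle+\tau N\langle V_z\Phi\rangle,\tag{6.1}$$
where $\mathcal E=N\Delta^2-(\tau-1)\Delta'+\tau\sum_jc_j\Delta[z,\zeta_j]$. Here $\Phi$ may be any weight. Lemma 8(a) and Cauchy's estimate give, in $L^2$,
$$\mathcal E=-\tau\sum_{|\operatorname{Im}\zeta_j|<\eta/2}\frac{c_j\Delta(\zeta_j)}{z-\zeta_j}+O\Big(\frac1{N\eta^2}\Big).\tag{6.2}$$

By (6.1) with $\Phi=1$, the gradient of $\mathcal R(W)$ in $z_k$ is $O(|\langle\mathcal E(z_k)\rangle|)$. Raise the points by replacing $\operatorname{Im}z_j$ with $\max(\operatorname{Im}z_j,\eta)$, and increase $\eta$ to $1$. The moving points are always the lowest ones, so the sum in (6.2) is empty.

At the end $\mathcal R=o(1)$ by (F1). This is uniform in the exponents by convexity, and in the points by the gradient bound. Therefore
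$$\mathcal R(W)=O\Big(\frac1{N\min_j\operatorname{Im}z_j}\Big)+o(1).\tag{6.3}$$
Together with Lemmas 8(b) and 10, this proves (i).

### Step 2: mesoscopic weights do not affect local statistics

Fix distinct $E_j\in(-2,2)$ and exponents $(\gamma_j,\alpha_j)$. Let $W_j^y$ be the one-point weight with these exponents at $E_j+iy/(N\rho(E_j))$. Fix $0<r<y_0$ and put $J_j=W_j^r/W_j^{y_0}$.

**Claim.** If $U$ is a weight whose lowest point has height $\gg1/N$, then $\langle\prod_j\widetilde J_j\rangle_U\to\prod_j\varrho(\gamma_j,\alpha_j)$. The positive function $\varrho$ depends only on $\beta$, $r$ and $y_0$.

By Lemma 8(b), all moments of the $J_j$ are bounded under any weight. The deterministic ratios $J_j/\widetilde J_j$ converge to positive limits.

*The case $U=1$.* We allow the base points to be $E_j+o(1)$. Let $x_i$ be the rescaled eigenvalues near one base point $E_N\to E$. Put $S_N(u)=\Delta(E_N+u/(N\rho(E)))/\rho(E)$. Then
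$$S_N(u)-S_N(iy)=\sum_i\Big(\frac1{u-x_i}-\frac1{iy-x_i}\Big)+o(1).$$
Lemma 8(a) gives $\|S_N(iy)\|_2\le C/y$ and $\mathbb E\sum_{|x_i|>L}x_i^{-2}\le C/L$. By (F2), $S_N$ therefore converges in law to a translation covariant functional of $\mathrm{Sine}_\beta$. Since $\log\widetilde J_j$ is a fixed linear functional of $S_N$, the mean $\mathbb E\widetilde J_j$ converges to a universal limit $\varrho(\gamma_j,\alpha_j)$.

Apply Lemma 9 to the weight $\prod J_j$, for which $b=0$. In $\mathbb E\prod\widetilde J_j$, we may replace any factor by its average over shifts $s\in[0,L]$. By ergodicity, this average tends to $\varrho$ in $L^2$ as $N\to\infty$ and then $L\to\infty$. So the expectation factorizes in the limit.

*General $U$.* Let $\Phi_s=\prod_jJ_j$, with the base points shifted to $E_j+s_j/N$. Raise the points of $U$ as in Step 1, up to a large fixed height $T$.

Let $z$ be a moving point, at height $\eta$. The coefficients of each $J_j$ add up to zero, so (5.1) gives, in $L^2$,
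$$NV_z\Phi_s=-\sum_j\frac{\partial_{s_j}\Phi_s}{z-E_j-s_j/N}+O\Big(\frac1{N\eta^2}\Big).$$
Equations (6.1) and (6.2) now compute the covariance of $X'(z)$ and $\Phi_s$. We obtain
$$\partial_\eta\langle\Phi_s\rangle=\sum_j\nu_j(\eta,s_j)\,\partial_{s_j}\langle\Phi_s\rangle+O\Big(\frac1{N\eta^2}\Big),$$
with deterministic real coefficients $\nu_j=O(1/\eta)$.

Follow the characteristic $ds_j/d\eta=-\nu_j$ from $s=0$. Along it $\langle\Phi_s\rangle$ changes by $o(1)$, and $s_j=O(\log N)$. At height $T$, (F1) shows that the normalized weight tends to $1$ in $L^2$ as $N\to\infty$ and then $T\to\infty$. This reduces the claim to the case $U=1$.

### Step 3: factorization

Let $W_0$ be a fixed weight with non-real points. For $y\ge y_0$ put
$$U^y=W_0\prod_jW_j^y,\qquad W^{(y)}=U^y\prod_jJ_j .$$
The weight we want to evaluate is $W^{(y_0)}=W_0\prod_jW_j^r$.

Consider (6.2) for $W^{(y)}$ at a moving point $z=E_k+i\eta$. The other clusters contribute $O(1)$, which is negligible over a path of length $O(1/N)$. For the terms of (6.2) from the same cluster,
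$$\frac1{z-\zeta_j}=\frac1{i\eta}+O\Big(\frac{|\operatorname{Im}\zeta_j|}{\eta^2}\Big),\qquad\langle\Delta(\zeta_j)\rangle=O\Big(\frac1{N|\operatorname{Im}\zeta_j|}\Big).$$
By Lemma 9, the sum of $c_j\langle\Delta(\zeta_j)\rangle$ over the whole cluster is $o(1)$. Its terms with $|\operatorname{Im}\zeta_j|\ge\eta/2$ are $O(1/N\eta)$. Hence $\langle\mathcal E\rangle=O(1/N\eta^2)+o(1)/\eta$. For fixed $y$ we conclude that
$$|\mathcal R(W^{(y_0)})-\mathcal R(W^{(y)})|\le C/y_0+o(1),$$
with $C$ independent of $y_0$ and $y$.

Next, write
$$\mathcal R(W^{(y)})=\mathcal R(U^y)+\log\Big\langle\prod_j\widetilde J_j\Big\rangle_{U^y}-\log\frac{\Gamma(W^{(y)})}{\Gamma(U^y)} .$$
Let $N\to\infty$ and then $y\to\infty$. The first term vanishes by (6.3). The second is given by the Claim. By the explicit covariance of $\mathcal X$, the last logarithm tends to
$$\sum_j\frac{\gamma_j^2+\alpha_j^2}{2\beta}\log\frac{(r+y_0)^2}{4ry_0}.$$
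So, for a universal function $f_{r,y_0}$,
$$\limsup_N\Big|\mathcal R\Big(W_0\prod_jW_j^r\Big)-\sum_jf_{r,y_0}(\gamma_j,\alpha_j)\Big|\le C/y_0 .$$
The case of one point shows that $f_{r,y_0}$ converges as $y_0\to\infty$.

Moving the points from height $r/N\rho$ to $1/4\pi N\rho$ multiplies $\Gamma$ asymptotically by $\prod_j(4\pi r)^{(\gamma_j^2+\alpha_j^2)/2\beta}$. Thus the analogue of (ii) holds at heights $r/N\rho$, with universal constants depending on $r$. By Lemma 10 these constants converge as $r\to0$, and (ii) follows. The limits are positive and finite by (i).

### Step 4: the constants

As $\eta\to0$, we have $|1-w^2|\to\sqrt{4-E^2}$ and
$$\operatorname{Var}\operatorname{Re}\mathcal X(E+i\eta)=-\beta^{-1}\log(2\eta)+o(1).$$
The covariance at distinct real points is $-\beta^{-1}\log|E-E'|$. This turns (ii) into the formula in (iii).

The value of $C_2(\gamma,0)$ follows from Krasovsky's theorem [Kr], which is (iii) for the GUE.

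For the GOE with $N=2m+1$, the variable $|\det(\sqrt NG)|$ has the law of a product $\sqrt2\,\chi_1\chi_3^2\chi_5^2\cdots\chi_N^2$ of independent chi variables [BL]. Hence
$$\mathbb E|\det G|^\gamma=N^{-\gamma N/2}\,2^{\gamma(m+1)}\,\frac{\Gamma(\frac{\gamma+1}2)}{\sqrt\pi}\prod_{j=1}^m\frac{\Gamma(j+\frac12+\gamma)}{\Gamma(j+\frac12)} .$$
Apply $\mathsf G(x+1+\gamma)/\mathsf G(x+1)\sim(2\pi)^{\gamma/2}e^{-\gamma x}x^{\gamma x+\gamma^2/2}$ at $x=N/2$, and compare with (iii) at $E=0$. This gives $C_1(\gamma,0)$. ∎

## 7. Proof of Theorem 3

We use the truncated second moment method of [Be, LOS, CFLW]. Put $q=(\gamma^2+\alpha^2)/\beta$. We may assume $0<q<2$. In the bulk, $\mathcal Z$ has bounded mean and covariance $-q\log|z-\bar z'|+O(1)$.

Let $\mathsf m_\eta(x)=e^{Z(x+i\eta)}/\mathbb Ee^{Z(x+i\eta)}$, and let $f\in C_c(-2,2)$. For fixed $\eta>0$, Theorem 2(ii) gives convergence of the finite-dimensional laws of $Z(\cdot+i\eta)$. Tightness follows from Theorem 2(i) and harmonicity. So $\int f\mathsf m_\eta$ converges in law to its analogue for $\mathcal Z$. As $\eta\to0$, that analogue converges to the integral of $f$ against the chaos [Be, Sha]. It remains to prove
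$$\lim_{\eta\to0}\limsup_N\mathbb E\Big|\int f\,(\mathsf m_0-\mathsf m_\eta)\Big|=0.\tag{7.1}$$

Choose $\varepsilon>0$ with $q/2+\varepsilon<1$. For $h\in\{0,\eta\}$, let $\hat{\mathsf m}_h(x)$ be $\mathsf m_h(x)$ times the indicator of the event
$$Z(x+ie^{-k})\le(q+\varepsilon)k\quad\text{for all integers }k_0\le k\le-\log\max(h,1/N).$$
By Theorem 2(i) and Chernoff's bound, the $k$-th condition fails with probability at most $Ce^{-ck}$ under the tilt by $\mathsf m_h(x)$. So truncation changes (7.1) by $O(e^{-ck_0})$.

The second moment of $\int f(\hat{\mathsf m}_0-\hat{\mathsf m}_\eta)$ is an alternating sum of four integrals of $\mathbb E\hat{\mathsf m}_h(x)\hat{\mathsf m}_{h'}(x')$. We split them at $|x-x'|=r$.

*Close pairs.* Let $k=\lfloor-\log\max(|x-x'|,h,h',1/N)\rfloor$. If $k\ge k_0$, bound the indicator by $e^{(q+\varepsilon)k-Z(x+ie^{-k})}$. Theorem 2(i) then gives
$$\mathbb E\hat{\mathsf m}_h(x)\hat{\mathsf m}_{h'}(x')\le Ce^{(q+\varepsilon)k+qk-2qk+qk/2}\le C|x-x'|^{-q/2-\varepsilon}.$$
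If $k<k_0$, the expectation is at most $C_{k_0}$. So close pairs contribute $O_{k_0}(r^{1-q/2-\varepsilon})$.

*Separated pairs.* Here $\mathbb E\mathsf m_h(x)\mathsf m_{h'}(x')\le C_r$. The same Chernoff bound lets us drop all conditions with $k>k_1$, at a cost of $C_re^{-ck_1}$.

Only finitely many conditions remain, at fixed non-real points. By Theorem 2(ii), the values of $Z$ at these points are asymptotically Gaussian under the two-point tilt. Let $N\to\infty$ and then $\eta\to0$. Each of the four expectations tends to $e^{\operatorname{Cov}(\mathcal Z(x),\mathcal Z(x'))}$ times the probability that
$$\mathcal Z(\cdot)+\operatorname{Cov}\big(\mathcal Z(\cdot),\mathcal Z(x)+\mathcal Z(x')\big)$$
satisfies the remaining conditions. The four integrals therefore cancel in the limit, by dominated convergence.

Now let $k_1\to\infty$, then $r\to0$, then $k_0\to\infty$. This proves (7.1). ∎

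## References

- [AZ] F. Augeri, O. Zeitouni, *Maximum of the characteristic polynomial of random Jacobi matrices*, arXiv:2512.13289.
- [Be] N. Berestycki, *An elementary approach to Gaussian multiplicative chaos*, Electron. Commun. Probab. 22 (2017).
- [BEYY] P. Bourgade, L. Erdős, H.-T. Yau, J. Yin, *Fixed energy universality for generalized Wigner matrices*, Comm. Pure Appl. Math. 69 (2016).
- [BH] P. Bourgade, J. Huang, *Loop equations characterize random matrix statistics*, arXiv:2607.07617.
- [BK] F. Benaych-Georges, A. Knowles, *Lectures on the local semicircle law for Wigner matrices*, arXiv:1601.04055.
- [BL] F. Bornemann, M. La Croix, *The singular values of the GOE*, Random Matrices Theory Appl. 4 (2015).
- [BLZ] P. Bourgade, P. Lopatto, O. Zeitouni, *Optimal rigidity and maximum of the characteristic polynomial of Wigner matrices*, arXiv:2312.13335.
- [BM] P. Bourgade, K. Mody, *Gaussian fluctuations of the determinant of Wigner matrices*, arXiv:1811.06815.
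- [BMP] P. Bourgade, K. Mody, M. Pain, *Optimal local law and central limit theorem for β-ensembles*, Comm. Math. Phys. 390 (2022).
- [BS] A. Borodin, E. Strahov, *Averages of characteristic polynomials in random matrix theory*, Comm. Pure Appl. Math. 59 (2006).
- [BWW] N. Berestycki, C. Webb, M. D. Wong, *Random Hermitian matrices and Gaussian multiplicative chaos*, arXiv:1701.03289.
- [CFLW] T. Claeys, B. Fahs, G. Lambert, C. Webb, *How much can the eigenvalues of a random Hermitian matrix fluctuate?*, arXiv:1906.01561.
- [Ch] C. Charlier, *Asymptotics of Hankel determinants with a one-cut regular potential and Fisher–Hartwig singularities*, Int. Math. Res. Not. (2019).
- [CL] G. Cipolloni, B. Landon, *Gaussian multiplicative chaos for i.i.d. matrices*, arXiv:2605.29962.
- [CMNN] R. Chhaibi, P.-L. Méliot, J. Najnudel, A. Nikeghbali, *Fisher–Hartwig asymptotics and critical moments for the circular beta ensemble*, arXiv:2611.02205.
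- [FF] P. Forrester, N. Frankel, *Applications and generalizations of Fisher–Hartwig asymptotics*, J. Math. Phys. 45 (2004).
- [GK] F. Götze, H. Kösters, *On the second-order correlation function of the characteristic polynomial of a Hermitian Wigner matrix*, Comm. Math. Phys. 285 (2009).
- [Jo] K. Johansson, *On fluctuations of eigenvalues of random Hermitian matrices*, Duke Math. J. 91 (1998).
- [Ki] P. Kivimae, *Gaussian multiplicative chaos for Gaussian orthogonal and symplectic ensembles*, arXiv:2012.09969.
- [Ko] H. Kösters, *On the second-order correlation function of the characteristic polynomial of a real symmetric Wigner matrix*, Electron. Commun. Probab. 13 (2008).
- [Kr] I. Krasovsky, *Correlations of the characteristic polynomials in the Gaussian unitary ensemble or a singular Hankel determinant*, Duke Math. J. 139 (2007).
- [KY] A. Knowles, J. Yin, *Anisotropic local laws for random matrices*, Probab. Theory Related Fields 169 (2017).
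- [LN] G. Lambert, J. Najnudel, *Subcritical multiplicative chaos and the characteristic polynomial of the CβE*, arXiv:2407.19817.
- [LOS] G. Lambert, D. Ostrovsky, N. Simm, *Subcritical multiplicative chaos for regularized counting statistics from random matrix theory*, Comm. Math. Phys. 360 (2018).
- [LS] B. Landon, P. Sosoe, *Applications of mesoscopic CLTs in random matrix theory*, Ann. Appl. Probab. 30 (2020).
- [Me] M. L. Mehta, *Random Matrices*, 3rd ed., Elsevier, 2004.
- [SF] E. Strahov, Y. Fyodorov, *Universal results for correlations of characteristic polynomials: Riemann–Hilbert approach*, arXiv:math-ph/0210010.
- [Sh] T. Shcherbina, *On the correlation function of the characteristic polynomials of the Hermitian Wigner ensemble*, arXiv:1006.2536.
- [Sha] A. Shamov, *On Gaussian multiplicative chaos*, J. Funct. Anal. 270 (2016).
- [TV] T. Tao, V. Vu, *Random matrices: universality of local eigenvalue statistics*, Acta Math. 206 (2011).
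- [VV] B. Valkó, B. Virág, *Continuum limits of random matrices and the Brownian carousel*, Invent. Math. 177 (2009).
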